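\documentclass[12pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\p}{\partial}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\dn}{\partial_{\mathbf n}}
\newcommand\supp{\operatorname{supp}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\numberwithin{equation}{section}

\begin{document}

\title[Distributional velocity fields]{Uniqueness for an inverse problem of the
steady state convection-diffusion equation with distributional velocity fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet-to-Neumann map of the steady state
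convection-diffusion equation determines every velocity field in the H\"older
class $C^\gamma(\Omega)$, $\gamma>-1/2$, in all dimensions $n\ge2$. The field
may be a distribution, and nothing is assumed about its size, divergence or
curl. The range of $\gamma$ is optimal, in the sense that the boundary map no
longer depends continuously on the field when $\gamma=-1/2$.
\end{abstract}

\maketitle

\section{Introduction}

\noindent The equilibrium temperature $u$ of a fluid moving with velocity $V$
solves the convection-diffusion equation
\begin{align}\label{eq:main}
   L_Vu:=(-\Delta+V\cdot\nabla)u&=0\quad\text{in }\Omega,\\
   u|_{\p\Omega}&=f. \nonumber
\end{align}
Here $\Omega\subset\R^n$, $n\ge2$, is a bounded domain with smooth boundary. We
are interested in very irregular $V$, and measure regularity in the H\"older
scale $C^\gamma=B^\gamma_{\infty,\infty}$. If $V=\sum V_\lambda$,
$\lambda=1,2,4,\dots$, is a Littlewood--Paley decomposition, then
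\[
   \|V\|_{C^\gamma}=\sup_\lambda\lambda^\gamma\|V_\lambda\|_{L^\infty},
\]
and $C^\gamma(\Omega)$ is the space of restrictions to $\Omega$. For positive
non-integer $\gamma$ these are the usual H\"older spaces on $\ov\Omega$. For
$-1<\gamma<0$ the elements of $C^\gamma(\Omega)$ are the divergences of
H\"older continuous vector fields of order $1+\gamma$.

If $V\in C^\gamma$, one expects $\nabla u\in C^{1+\gamma}$, and the product
$V\cdot\nabla u$ then has a meaning when $\gamma+(1+\gamma)>0$, that is, when
$\gamma>-1/2$. This range is familiar from diffusions with distributional drift
\cite{FIR}. For $-1/2<\gamma<0$ and $f\in C^{2+\gamma}(\p\Omega)$, the problem
\eqref{eq:main} has a unique solution $u\in C^{2+\gamma}(\Omega)$, see Lemma
\ref{lem:direct}. It is continuously differentiable up to the boundary, so the
Dirichlet-to-Neumann map (DN-map) is defined classically by
\[
   \Lambda_Vf:=\dn u|_{\p\Omega},
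\]
where $\mathbf n$ is the outer unit normal. It records the heat flux produced by
a boundary temperature. The inverse problem is to find $V$ from $\Lambda_V$, and
our main result is that uniqueness holds in the whole range.

\begin{thm}\label{thm:main}
Let $n\ge2$ and $V_1,V_2\in C^\gamma(\Omega,\R^n)$ with $\gamma>-1/2$. If
$\Lambda_{V_1}f=\Lambda_{V_2}f$ for all $f\in C^\infty(\p\Omega)$, then
$V_1=V_2$ in $\Omega$.
\end{thm}

For $\gamma\le-1/2$ the DN-map cannot be defined by approximating $V$ with
smooth fields.

\begin{prop}\label{prop:sharp}
There are $V_N\in C_0^\infty(\Omega,\R^n)$ and $f\in C^\infty(\p\Omega)$ such
that $V_N\to0$ in $C^{-1/2}$, while $\Lambda_{V_N}f$ converges uniformly to a
function different from $\Lambda_0f$.
\end{prop}

For $n\ge3$ uniqueness was proved by Cheng, Nakamura and Somersalo \cite{CNS}
for smooth fields, by Salo \cite{Sa} for Lipschitz fields, and by Knudsen and
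Salo \cite{KS} for H\"older fields with bounded divergence. Pohjola \cite{Po}
removed the condition on the divergence when $\gamma>2/3$. Krupchyk and Uhlmann
\cite{KU2} treated the classes $H^1\cap L^\infty$ and $H^{2/3}\cap C^{0,1/3}$,
also on certain manifolds. For $n=2$, Cheng and Yamamoto \cite{CY} proved
uniqueness in $L^p$, $p>2$. Theorem \ref{thm:main} includes all H\"older
continuous fields, all bounded measurable fields, and fields that are not even
measures.

Our first remark concerns the Calder\'on problem, which is the special case
$V=-\nabla\log\sigma$. In the plane it is solved for bounded measurable $\sigma$
\cite{AP}. For $n\ge3$ uniqueness is known for smooth \cite{SU}, Lipschitz
\cite{CR} and $W^{1,n}$ conductivities \cite{CJLT1}, while \cite{O1} gives a
bounded measurable counterexample for $n=3$. Recent preprints treat
$\sigma\in C^\alpha$ with $\alpha>0.8146\ldots$ for $n=3$ \cite{Li} and with
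$\alpha>\sqrt3-1$ for $n\ge3$ \cite{CJLT2}. The latter also covers $W^{1,2}$ and
announces $\alpha>11/16$ for $n=3$. Theorem \ref{thm:main} gives $\alpha>1/2$,
even in the presence of an unknown incompressible flow.

\begin{cor}\label{cor}
Let $1/2<\alpha<1$. For $j=1,2$ let $\sigma_j\in C^\alpha(\Omega)$ be positive
on $\ov\Omega$, and let $b_j\in C^{\alpha-1}(\Omega,\R^n)$ be divergence free.
If the maps $u|_{\p\Omega}\mapsto\sigma_j\dn u$ of the equations
\[
   -\nabla\cdot(\sigma_j\nabla u)+b_j\cdot\nabla u=0
\]
coincide, then $\sigma_1=\sigma_2$ and $b_1=b_2$.
\end{cor}

We do not claim that $1/2$ is optimal in the corollary. Proposition
\ref{prop:sharp} is about general fields.

Our second remark concerns the method. The proofs in
\cite{CNS,Sa,KS,Po,KU2} pass to a magnetic Schr\"odinger operator with electric
potential $V^2/4-\nabla\cdot V/2$ and use complex geometric optics solutions.
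This potential is not defined for our fields, and we use no such solutions. We
construct instead a kernel $K(x,y)$, $x\ne y$, which solves the first equation in
$x$ and the transpose of the second in $y$. At first we only know that $K$ grows
at most like $\exp(C|x-y|^{-\kappa})$. But $K$ also solves an ultrahyperbolic
equation, for which the tubes $|x-y|=r$ are characteristic. This allows Carleman
weights that are arbitrarily concave in $|x-y|$, and they reduce the growth to a
power of $|x-y|$. We then show that $K$ is less singular than a dipole, which
forces the two equations to have the same local solutions.

Kernels that solve one equation in each variable go back to the transformation
operators of inverse scattering theory, see \cite{Fa}. Green's functions were
continued from the boundary in \cite{LU}, and, as we understand it, a
continuation of mixed Green's kernels underlies the recent work \cite{O2} on
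smooth anisotropic conductivities. Our Carleman estimates are proved by the
classical commutator method \cite{Ho} and shifted to negative norms as in
\cite{ST,KU1}. The balance between convexity and roughness that produces the
exponent $1/2$ also appears in the unique continuation theorem of \cite{Li}.

In section 2 we reduce Theorem \ref{thm:main} to a statement about $K$. The
kernel is constructed in section 3. Section 4 proves that it has polynomial
growth, and section 5 bounds the order of its singularity. The appendices contain
the direct problem, the proof of Proposition \ref{prop:sharp} and two Carleman
estimates.

\section{Reduction to a two-point kernel}

We may assume that $\gamma=-\beta$ with $0<\beta<1/2$. After a dilation
$\ov\Omega\subset B(0,1)$, and we put $B=B(0,5)$. We write $\|\cdot\|$ for the
$L^2$ norm, $\langle\cdot,\cdot\rangle$ for the bilinear duality, $E$ for the
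standard fundamental solution of $-\Delta$, and
$L_V^tv=-\Delta v-\nabla\cdot(Vv)$. Let
\[
   \|f\|_{s,\mu}=\|(1-\Delta/\mu^2)^{s/2}f\|,\qquad \mu\ge1.
\]

Multiplication is continuous from $C^\gamma\times B^s_{p,\infty}$ to
$B^\gamma_{p,\infty}$ for $s>\beta$ and $1\le p\le\infty$
\cite[Theorems 2.82 and 2.85]{BCD}. Mollifications of $V\in C^\gamma$ converge to
$V$ in $C^{\gamma'}$ for $\gamma'<\gamma$. Thus all products below are limits of
ordinary products. In particular they are local, and obey the associative and
Leibniz rules. We need the following quantitative version.

\begin{lem}\label{lem:mult}
$\|Vf\|_{-1/2,\mu}\le C\mu^\beta\|V\|_{C^\gamma}\|f\|_{1/2,\mu}$ for
$\mu\ge1$.
\end{lem}
\begin{proof}
Let $\|V\|_{C^\gamma}=1$. The sum of the $V_\lambda$ with $\lambda\le\mu$ is
bounded by $C\mu^\beta$. If $\lambda>\mu$, then $\int V_\lambda fg\,dx$ vanishes
when both $f$ and $g$ have frequencies below $\lambda/8$. Hence
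\[
   \Big|\int V_\lambda fg\,dx\Big|\le
   C\lambda^\beta(\mu/\lambda)^{1/2}\|f\|_{1/2,\mu}\|g\|_{1/2,\mu}.
\]
Sum over $\lambda>\mu$, using $\beta<1/2$.
\end{proof}

So $L_V$ maps $H^{3/2}$ to $H^{-1/2}$, and $L_V^t$ maps $H^{1/2}$ to $H^{-3/2}$.
Solutions of $L_Vu=0$ are taken in $H^{3/2}_{\rm loc}$, and those of $L^t_Vv=0$
in $H^{1/2}_{\rm loc}$.

\begin{lem}\label{lem:reg}
If $L_Vu=0$ and $L^t_Vv=0$ in $B(0,2)$, then
\[
 \|u\|_{C^{2+\gamma}(B(0,1))}\le C\|u\|_{L^2(B(0,2))},\qquad
 \|v\|_{C^{1+\gamma}(B(0,1))}\le C\|v\|_{L^2(B(0,2))},
\]
where $C$ depends only on $n$, $\gamma$ and a bound for $\|V\|_{C^\gamma}$.
\end{lem}
\begin{proof}
If $u\in B^{3/2}_{p,\infty}$ locally, then $\Delta u\in B^\gamma_{p,\infty}$.
Hence $u\in B^{2+\gamma}_{p,\infty}\subset B^{3/2}_{p',\infty}$ locally, with
$1/p'=\max\{0,1/p-(1/2-\beta)/n\}$. Finitely many steps lead from $p=2$ to
$p=\infty$. This bounds the $C^{2+\gamma}$ norm by the $H^{3/2}$ norm on a
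larger ball, with a constant polynomial in the inverse difference of the radii.
Interpolation and the usual iteration over radii replace $H^{3/2}$ by $L^2$. For
$v$ all indices are lowered by one.
\end{proof}

Rescaling a ball of radius $r\le1$ to unit size replaces $V$ by
$rV(x_0+r\,\cdot)$, and
\begin{equation}\label{eq:scale}
   \|rV(x_0+r\,\cdot)\|_{C^\gamma}\le Cr^{1+\gamma}\|V\|_{C^\gamma}.
\end{equation}
Lemma \ref{lem:reg} therefore holds uniformly at all small scales.

Since $-1<\gamma<0$, the characteristic function of $\Omega$ is a multiplier of
$C^\gamma$, and no nonzero element of $C^\gamma$ is supported in $\p\Omega$
\cite[2.8.7 and 2.9]{Tr}. We extend $V_1$ and $V_2$ by zero and write
\[
   L_j=L_{V_j},\qquad W=V_1-V_2,\qquad \sW=L_1-L_2=W\cdot\nabla .
\]
The boundary measurements enter only through the next lemma.

\begin{lem}\label{lem:data}
Under the assumptions of Theorem \ref{thm:main}, if $L_2u=0$ near $\ov\Omega$,
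then $\sW u=L_1g$ for some $g\in H^{3/2}(\R^n)$ supported in $\ov\Omega$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:reg}, $f=u|_{\p\Omega}$ belongs to $C^{2+\gamma}(\p\Omega)$.
Approximating $f$ by smooth functions in $C^{2+\gamma'}$, with
$-1/2<\gamma'<\gamma$, we see from Lemma \ref{lem:direct} that
$\Lambda_{V_1}f=\Lambda_{V_2}f$. Let $u_1$ solve $L_1u_1=0$ in $\Omega$ with
boundary value $f$. Then $g=u-u_1$ vanishes on $\p\Omega$ together with its
gradient, so its zero extension is in $C^{2+\gamma}(\R^n)\subset
H^{3/2}_{\rm loc}$. The distribution $L_1g-\sW u\in C^\gamma$ is supported in
$\p\Omega$, and hence is zero.
\end{proof}

The main step is the following proposition. Let $S=\{w\in\R^n:1/2<|w|<2\}$.

\begin{prop}\label{prop:K}
Suppose that the conclusion of Lemma \ref{lem:data} holds. Then there is a
continuous function $K$ on $\{(x,y)\in B\times B:x\neq y\}$ with these
properties.
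\begin{enumerate}[(i)]
\item $L_2^tK(x,\cdot)=0$ in $B\setminus\{x\}$ and $L_1K(\cdot,y)=0$ in
$B\setminus\{y\}$. If $f\in H^{-1/2}$ has compact support in $B$, then
$Kf(x)=\langle f,K(x,\cdot)\rangle$ solves $L_1Kf=0$ in $B\setminus\supp f$.
\item $K(x,y)-E(x-y)$ extends to a smooth function on
$(B\setminus\ov\Omega)^2$, harmonic in each variable.
\item There is $\nu<n-1$ such that for all small $r$
\[
   \int_S\int_{|y|<2}|K(y+rw,y)|^2\,dy\,dw\le Cr^{-2\nu}.
\]
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u$ solve $L_2u=0$ in an open set $U\subset B$. For $x\in U$ put
\[
   Tu(x)=\langle L_2(\chi u),K(x,\cdot)\rangle ,
\]
where $\chi\in C_0^\infty(U)$ equals $1$ near $x$. By (i) this does not depend
on $\chi$, and $L_1Tu=0$ in $U$. Constants solve $L_2u=0$, and (ii) gives $T1=1$
in $B\setminus\ov\Omega$. Thus $T1-1$ is a solution of $L_1$ with compact support
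in $B$. By \eqref{eq:apriori} below, $T1=1$ everywhere.

Now let $x$ range over a ball $U'\Subset U\cap B(0,3/2)$. Take
$\chi=\chi_0((\cdot-x)/r)$, where $\chi_0\in C_0^\infty(B(0,2))$ and
$\nabla\chi_0$ has compact support in $S$. The function $u(x+r\,\cdot)-u(x)$ has
norm $O(r)$ in $C^{2+\gamma}(B(0,2))$. Rescaling, and applying Lemma
\ref{lem:reg} to $K(x,\cdot)$, we find
\[
  |Tu(x)-u(x)|=|T(u-u(x))(x)|\le Cr^{n-1}\|K(x,x+r\,\cdot)\|_{L^2(S)}.
\]
By (iii) the right hand side is $O(r^{n-1-\nu})$ in $L^2(U')$. Letting $r\to0$
gives $Tu=u$ in $U'$. Hence $L_1u=0$, and so $W\cdot\nabla u=0$ in $U'$.

By Lemma \ref{lem:direct}, near each point there are solutions $u_1,\dots,u_n$
of $L_2u_i=0$ whose Jacobian matrix is invertible. The inverse has entries in
$C^{1+\gamma}$. Multiplying the equations $W\cdot\nabla u_i=0$ by it gives $W=0$.
\end{proof}

\textbf{Remark.} If $V_j\in L^\infty$, the smoothness of $\p\Omega$ is not
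needed. For a Lipschitz domain, equality of the weakly defined DN-maps gives
$g\in H^1_0(\Omega)$ with $L_1g=\sW u\in L^2$ in $\R^n$. Then $g\in H^2(\R^n)$,
which is the conclusion of Lemma \ref{lem:data}.

\begin{proof}[Proof of Corollary \ref{cor}]
Put $\gamma=\alpha-1$ and $V_j=(b_j-\nabla\sigma_j)/\sigma_j\in C^\gamma$. The
equations are $L_{V_j}u=0$, and $\sigma_1\Lambda_{V_1}=\sigma_2\Lambda_{V_2}$.
As maps from $C^{2+\gamma}(\p\Omega)$ to $C^{1+\gamma}(\p\Omega)$, the elliptic
operator $\Lambda_0$ is Fredholm, and $\Lambda_{V_j}-\Lambda_0$ is compact by the
proof of Lemma \ref{lem:direct}. So multiplication by $s=\sigma_1-\sigma_2$ is
compact on $C^{1+\gamma}(\p\Omega)$, which forces $s=0$ on $\p\Omega$. Theorem
\ref{thm:main} gives $V_1=V_2=:V$, and then $\nabla s+Vs=b_1-b_2$.

Given $\varphi\in C_0^\infty(\Omega)$, solve $L_Vu=\varphi$ with
$u|_{\p\Omega}=0$. For $\beta<t<1/2$ we have $s\in H_0^{1-t}(\Omega)$ and
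$u\in H_0^{1+t}(\Omega)$. Approximating first $s$ and then $u$ by test functions,
we get
\[
  \int_\Omega s\varphi\,dx=\langle\nabla s+Vs,\nabla u\rangle
  =\langle b_1-b_2,\nabla u\rangle=0 .
\]
Thus $s=0$ and $b_1=b_2$.
\end{proof}

\section{Construction of the kernel}

Fix $\vartheta$ with $2\beta<\vartheta<1$ and let
$\kappa=\vartheta/(1-\vartheta)$. We first construct fundamental solutions that
respect a linear weight up to a subexponential loss.

\begin{lem}\label{lem:G}
Let $V\in C^\gamma(\R^n,\C^n)$ and $\zeta\in\R^n$, and put
$L_\zeta=e^{-\zeta\cdot x}L_Ve^{\zeta\cdot x}$. Then
\begin{equation}\label{eq:apriori}
 \|u\|_{H^{3/2}}\le Ce^{C|\zeta|^\vartheta}\|L_\zeta u\|_{H^{-1/2}},\qquad
 \|u\|_{H^{1/2}}\le Ce^{C|\zeta|^\vartheta}\|L^t_\zeta u\|_{H^{-3/2}}
\end{equation}
for $u$ in $H^{3/2}$, respectively $H^{1/2}$, with compact support in $B$.
Moreover there is a linear operator
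$G^\zeta:H^{-1/2}_{\rm comp}(B)\to H^{3/2}(B)$ such that
\[
   L_VG^\zeta f=f\ \text{ in }B,\qquad
   G^\zeta L_Vu=u\ \text{ for }u\in H^{3/2}_{\rm comp}(B),
\]
and
\begin{equation}\label{eq:type}
   \|e^{-\zeta\cdot x}G^\zeta e^{\zeta\cdot x}f\|_{H^{3/2}(B)}
   \le Ce^{C|\zeta|^\vartheta}\|f\|_{H^{-1/2}}.
\end{equation}
\end{lem}
\begin{proof}
Let $\tau=|\zeta|$ be large, $M=\tau^\vartheta$ and
$\varphi=\mp\zeta\cdot x+M|x|^2/2$. By Lemma \ref{lem:mult}, for
$u\in C_0^\infty(B)$,
\begin{align*}
  \|V\cdot(\nabla-\nabla\varphi)u\|_{-1/2,\tau}
     &\le C\tau^{1+\beta}\|u\|_{3/2,\tau},\\
  \|(\nabla-\nabla\varphi)\cdot(Vu)\|_{-3/2,\tau}
     &\le C\tau^{1+\beta}\|u\|_{1/2,\tau}.
\end{align*}
Since $\tau^\beta=o(\sqrt M)$, these terms are absorbed in Proposition
\ref{prop:CE1} with $s=-1/2$ and $s=-3/2$. Removing the factor $e^{M|x|^2/2}$ and
passing to the ordinary Sobolev norms costs at most $Ce^{CM}$. This proves
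\eqref{eq:apriori} for large $\zeta$. The case of bounded $\zeta$ follows from
that of one fixed large $\zeta$.

Project orthogonally onto the closure of $L_\zeta C_0^\infty(B)$ in $H^{-1/2}$
and invert $L_\zeta$ there. By the first estimate this gives an operator
$Q:H^{-1/2}\to H^{3/2}$ with $QL_\zeta u=u$ for $u\in C_0^\infty(B)$. Doing the
same for $L_\zeta^t$ and transposing gives $R:H^{-1/2}\to H^{3/2}$ with
$L_\zeta Rf=f$ in $B$. Both have norm at most $Ce^{C|\zeta|^\vartheta}$. The
operator
\[
   G^\zeta=e^{\zeta\cdot x}\big(Q+R(I-L_\zeta Q)\big)e^{-\zeta\cdot x}
\]
has all the stated properties.
\end{proof}

Let $G_j^\zeta$ be these operators for $L_j$. If $L_2u=0$ near $\ov\Omega$, then
\begin{equation}\label{eq:swap}
   G_1^0\sW u=G_1^\zeta\sW u\qquad\text{for every }\zeta,
\end{equation}
because both sides equal the function $g$ of Lemma \ref{lem:data}. Define
\[
   K_\zeta=G_1^0+G_1^0\sW G_2^\zeta .
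\]
For $f\in H^{-1/2}_{\rm comp}(B)$ and $u\in H^{3/2}_{\rm comp}(B)$ we have in $B$
\begin{equation}\label{eq:Kzeta}
   L_1K_\zeta f=f+\sW G_2^\zeta f,\qquad K_\zeta L_2u=G_1^0L_1u=u .
\end{equation}
Since $(G_2^\zeta-G_2^{\zeta'})f$ solves $L_2$ in $B$, \eqref{eq:swap} gives
\[
   K_\zeta-K_{\zeta'}=G_1^\zeta\sW(G_2^\zeta-G_2^{\zeta'}).
\]
Hence for $|\zeta-\zeta'|\le1$ the operator $K_\zeta-K_{\zeta'}$ satisfies the
bound \eqref{eq:type}, with a larger $C$.

Let $x_0,y_0\in B$ and $\rho=|x_0-y_0|>0$. Put $U=B\cap B(x_0,\rho/10)$ and
$U'=B\cap B(y_0,\rho/10)$, and let $\zeta$ lie in the cone
\begin{equation}\label{eq:cone}
   \zeta\cdot(x_0-y_0)\le-\rho|\zeta|/2 .
\end{equation}
If an operator $A_\zeta$ satisfies \eqref{eq:type} and $f$ is supported in $U'$,
then, using cutoffs to the concentric balls of radius $\rho/8$,
\begin{equation}\label{eq:small}
  \|A_\zeta f\|_{H^{3/2}(U)}\le
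  C\rho^{-C}\exp\big(C|\zeta|^\vartheta-\rho|\zeta|/4\big)\|f\|_{H^{-1/2}}.
\end{equation}
Apply this to $K_\zeta-K_{\zeta'}$ along chains of unit steps, on rays and on
spheres. It follows that $K_\zeta f$ converges in $H^{3/2}(U)$ as
$\zeta\to\infty$ in the cone. We call the limit $Kf$. Summing along a ray from
the origin gives
\begin{equation}\label{eq:Kop}
   \|Kf\|_{H^{3/2}(U)}\le C\exp(C\rho^{-\kappa})\|f\|_{H^{-1/2}} .
\end{equation}
If two sets $U\times U'$ overlap, the corresponding cones have a common ray. So
the limits define one distribution kernel $K$ off the diagonal.

By \eqref{eq:small}, $G_2^\zeta f\to0$ in $H^{3/2}(U)$. Thus \eqref{eq:Kzeta}
shows that $L_1Kf=0$ and $KL_2u=0$ in $U$ when $f$ and $u$ are supported in $U'$.
By Lemma \ref{lem:reg} and \eqref{eq:Kop}, the quantities
\begin{equation}\label{eq:functionals}
   Kf(x),\qquad \nabla Kf(x),\qquad
   \frac{\nabla Kf(x)-\nabla Kf(x')}{|x-x'|^{1+\gamma}}
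\end{equation}
are bounded linear functionals of $f$, locally uniformly in $x,x'\in U$. They are
therefore represented by functions of $y$ in $H^{1/2}_{\rm loc}(U')$, and these
solve $L_2^tv=0$. By Lemma \ref{lem:reg} again, they are locally bounded in
$C^{1+\gamma}$. Hence $K$ is a continuous function and satisfies (i) of
Proposition \ref{prop:K}. For $x,y$ in a compact subset of $B$,
\begin{equation}\label{eq:rough}
   |K(x,y)|\le C\exp(C|x-y|^{-\kappa}).
\end{equation}
Since $1+\gamma>1/2$, the Slobodeckij formula in each variable shows also that
$K$ belongs locally to the Hilbert tensor product $H^{3/2}_x\otimes H^{1/2}_y$.
By Lemma \ref{lem:reg}, applied in $x$ and then in $y$, its norm in this space on
a product of balls is bounded by its $L^2$ norm on a larger product. After
rescaling, the bound is uniform at small scales.

If $f$ is supported in $U'\setminus\ov\Omega$, then $G_2^\zeta f$ solves $L_2$
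near $\ov\Omega$. By \eqref{eq:swap} and \eqref{eq:small},
$G_1^0\sW G_2^\zeta f=G_1^\zeta\sW G_2^\zeta f\to0$ in $U$. So $K$ is the kernel
of $G_1^0$ when $y\notin\ov\Omega$. On $(B\setminus\ov\Omega)^2$ that kernel is a
fundamental solution of $-\Delta$ in each variable. Its difference from $E(x-y)$
is then harmonic in each variable, and hence smooth. This proves (ii).

\section{Polynomial growth at the diagonal}\label{sec:poly}

For $0<r\le1$ we introduce variables $(z,w)$ by
\[
   x=z+rw/2,\qquad y=z-rw/2,\qquad k_r(z,w)=K(x,y).
\]
Let $\p_z,\p_w$ be the gradients in these variables and
\[
   X=r\nabla_x=\p_w+\tfrac r2\p_z,\qquad Y=r\nabla_y=-\p_w+\tfrac r2\p_z .
\]
Write $V_1=V_1(x)$ and $V_2=V_2(y)$. For $w\ne0$ the function $k_r$ is
annihilated by
\begin{align*}
  \cP_1k&=X^2k-rV_1\cdot Xk,\qquad \cP_2k=Y^2k+rY\cdot(V_2k),\\
  \cP_3k&=r^{-1}(\cP_1-\cP_2)k
        =2\,\p_z\cdot\p_wk-(V_1-V_2)\cdot Xk-r\p_z\cdot(V_2k).
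\end{align*}
The principal part of $\cP_3$ does not degenerate as $r\to0$, and this is what we
exploit. All constants in this section are independent of $r$.

For $m\ge1$ define the Fourier multipliers
\begin{gather*}
  \lambda_x=(1-X^2/m^2)^{1/2},\quad \lambda_y=(1-Y^2/m^2)^{1/2},\quad
  \lambda_z=(1-\Delta_z/m^2)^{1/2},\\
  \varpi=\lambda_z^{1/2}\lambda_x+\lambda_x^{3/2}\lambda_y^{1/2},\qquad
  q=\lambda_z^{-1/2}(1-r^2\Delta_z/m^2)^{-1/2}.
\end{gather*}
We write $\varpi_1$ for $\varpi$ with $m=1$. Every product $a$ of powers of these
symbols satisfies $a(\xi+\xi')\le C(1+|\xi'|)^Ca(\xi)$, uniformly in $m$ and $r$.
So multiplication by a function in $C_0^\infty$ is bounded in the norm
$\|a\,\cdot\|$, with a bound depending on finitely many derivatives of the
function. Since $X+Y=r\p_z$,
\begin{equation}\label{eq:varpi}
   \varpi\le Cr^{-1/2}\lambda_x^{3/2}\lambda_y^{1/2}.
\end{equation}
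Apply Lemma \ref{lem:mult} in the variable $x$ or $y$ with $\mu=m/r$, and in the
variable $z$ with $\mu=m$. With \eqref{eq:varpi} we get
\begin{align}
 \|\varpi\lambda_x^{-2}\,rV_1g\|&\le
    Cr^{1/2-\beta}m^\beta\|\lambda_x^{1/2}\lambda_y^{1/2}g\|,\label{eq:r1}\\
 \|\varpi\lambda_y^{-1}\,rV_2g\|&\le
    Cr^{1/2-\beta}m^\beta\|\lambda_x^{3/2}\lambda_y^{1/2}g\|,\label{eq:r2}\\
 \|\lambda_z^{-1/2}V_jg\|&\le Cm^\beta\|\lambda_z^{1/2}g\|.\label{eq:r3}
\end{align}
Consequently $\|\cP_iv\|_{(i)}\le Cm^{1/2}\|\varpi v\|$ for $i=1,2,3$, where
\begin{gather*}
  \|f\|_{(1)}=m^{-2}\|\varpi\lambda_x^{-2}f\|,\qquad
  \|f\|_{(2)}=m^{-2}\|\varpi\lambda_y^{-2}f\|,\\
  \|f\|_{(3)}=m^{-3/2}\|qf\| .
\end{gather*}

Let $\Sigma=\{|z|<4,\ 1/8<|w|<4\}$. In the next estimate there is no condition on
$F''$.

\begin{prop}\label{prop:system}
Let $F\in C^\infty(0,\infty)$ with $F'>0$, and let
$\Phi=F(|w|)+\varepsilon|z|^2/2$, where $\varepsilon>0$ is small enough depending
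on $F$. There are $C$ and $m_0$ such that for $m\ge m_0$ and $0<r\le1$
\begin{equation}\label{eq:system}
   \|\varpi v\|\le C\sum_{i=1}^3\|e^{m\Phi}\cP_ie^{-m\Phi}v\|_{(i)}
\end{equation}
whenever $v$ has compact support in $\Sigma$ and $\|\varpi v\|<\infty$.
\end{prop}
\begin{proof}
By density we may take $v\in C_0^\infty(\Sigma)$. Denote the three terms in the
sum by $I_1,I_2,I_3$. Expanding the conjugated operator $\cP_1$ gives
$\lambda_x^2v=g_1+g_2$, where
\begin{align*}
 g_1&=v-2m^{-1}X\Phi\cdot Xv+(|X\Phi|^2-m^{-1}X^2\Phi)v,\\
 g_2&=-m^{-2}\big(e^{m\Phi}\cP_1e^{-m\Phi}v+rV_1\cdot(X-mX\Phi)v\big).
\end{align*}
We have $\|\varpi\lambda_x^{-1}g_1\|\le C\|\varpi v\|$, and by \eqref{eq:r1}
$\|\varpi\lambda_x^{-2}g_2\|\le I_1+Cm^{\beta-1}\|\varpi v\|$. Thus for $R\ge1$
\[
   \|1_{\{\lambda_x\ge R\}}\varpi v\|\le I_1+C(R^{-1}+m^{\beta-1})\|\varpi v\|.
\]
In the same way $\cP_2$ and \eqref{eq:r2} give this inequality with $\lambda_y$
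and $I_2$. Fix $R$ so large that these errors can be absorbed when $m$ is large.
On the remaining set, where $\lambda_x,\lambda_y<R$, we have
$\varpi\le C_R\lambda_zq$. Therefore
\begin{equation}\label{eq:elliptic}
   \|\varpi v\|\le C(I_1+I_2+\|\lambda_zqv\|).
\end{equation}
By Proposition \ref{prop:CE2},
\[
   \|\lambda_zqv\|\le
   Cm^{-3/2}\|q\,e^{m\Phi}(\p_z\cdot\p_w)e^{-m\Phi}v\| .
\]
By \eqref{eq:r3} the other two terms of $\cP_3$ satisfy
\begin{multline*}
 \|q(V_1-V_2)\cdot(X-mX\Phi)v\|+\|q\,r(\p_z-m\varepsilon z)\cdot(V_2v)\|\\
 \le Cm^{1+\beta}\|\lambda_z^{1/2}\lambda_xv\| .
\end{multline*}
Hence $\|\lambda_zqv\|\le CI_3+Cm^{\beta-1/2}\|\varpi v\|$. As $\beta<1/2$, the
last term is absorbed in \eqref{eq:elliptic}.
\end{proof}

Fix $\chi_1\in C_0^\infty(B(0,3))$ equal to $1$ on $B(0,2)$, and
$\psi\in C_0^\infty(S)$ with $\sum_{j\in\mathbb Z}\psi(2^jw)=1$ for $w\neq0$. For
small dyadic $r$ put
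\[
   N(r)=r^{3/2-n}+\|\varpi_1(\chi_1(z)\psi(w)k_r)\| .
\]
Let $\eta\in C_0^\infty(\{|z|<4,\ w\ne0\})$ and let $O$ be a bounded
neighbourhood of $\supp\eta$ that stays away from $w=0$. Cover $\supp\eta$ by
products of small balls in the variables $(x/r,y/r)$, and sum the squares of the
local $H^{3/2}\otimes H^{1/2}$ bounds of section 3. For $m=1$ and small $r$ this
gives
\begin{equation}\label{eq:interior}
   \|\lambda_x^{3/2}\lambda_y^{1/2}(\eta k_r)\|\le C\|k_r\|_{L^2(O)} .
\end{equation}
Together with \eqref{eq:rough} and \eqref{eq:varpi} we obtain
\begin{equation}\label{eq:Nrough}
   N(r)\le C\exp(Cr^{-\kappa}).
\end{equation}
For $2\le|z|\le4$, property (ii) shows that $k_r$ and its derivatives are
$O(r^{3/2-n})$, locally uniformly in $w\neq0$. Also
$k_r(z,w)=k_{2^{-j}r}(z,2^jw)$. It follows that
\begin{equation}\label{eq:shells}
   \|\varpi_1(\eta k_r)\|\le C_\eta\sum_jN(2^{-j}r),
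\end{equation}
the sum being over those $j$ for which $\psi(2^jw)\eta\not\equiv0$.

\begin{prop}\label{prop:poly}
There is $\nu<\infty$ with $N(r)\le Cr^{-\nu}$.
\end{prop}
\begin{proof}
Let $A=2^{3\kappa+4}$. Choose $F$ with $F'>0$ and
\[
   F(1/4)\le-A-2,\qquad F(1/2)=0,\qquad F(4)\le1/2,
\]
and take $\varepsilon\le1/16$ in Proposition \ref{prop:system}. Let
$\chi\in C_0^\infty(\Sigma)$ equal $1$ near $\{|z|\le3,\ 1/4\le|w|\le2\}$. We
apply \eqref{eq:system} to $v=e^{m\Phi}\chi k_r$.

The distributions $\cP_i(\chi k_r)$ are supported in the union of the three open
parts of $\Sigma$ defined by $|w|<1/4$, by $|w|>2$ and by $|z|>3$. On the first
part $\Phi\le-A-1$, and on all of $\Sigma$ we have $\Phi\le1$. We separate the
parts by a partition of unity and use $\|\cP_iv\|_{(i)}\le Cm^{1/2}\|\varpi v\|$
and \eqref{eq:shells}. The third part contributes at most $Cm^Ce^mr^{3/2-n}$.
Passing between $\varpi$ and $\varpi_1$ costs only a power of $m$, and
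$\Phi\ge0$ on the support of $\chi_1\psi$. After increasing $m_0$ we obtain, for
all $m\ge m_0$ and all small dyadic $r$,
\begin{equation}\label{eq:three}
   N(r)\le e^{2m}\big(N(2r)+N(4r)\big)+e^{-Am}\big(N(r/4)+N(r/8)\big).
\end{equation}

Fix a large $j_0$, and put $a_j=\log\max_{j_0\le i\le j}N(2^{-i})$ and
$d_j=a_j-a_{j-1}\ge0$. For $j\ge j_0+2$ take $r=2^{-j}$ and
$m=m_0+(a_{j+3}-a_{j-1})/A$ in \eqref{eq:three}. This gives
\[
   d_j\le C_0+\frac2A(d_j+d_{j+1}+d_{j+2}+d_{j+3}),\qquad C_0=2m_0+\log4 .
\]
By \eqref{eq:Nrough}, $D_J=\sup_{j\ge J}2^{-\kappa(j-J)}d_j$ is finite. For
$J\ge j_0+2$ the last inequality yields
\[
   D_J\le C_0+8A^{-1}2^{3\kappa}D_J=C_0+D_J/2 .
\]
Thus $d_J\le2C_0$ for all such $J$, and $a_j$ grows at most linearly.
\end{proof}

\section{The order of the singularity}

It remains to prove (iii) of Proposition \ref{prop:K}. We now use the variables
$(y,w)$ with $x=y+rw$. In these variables $X=\p_w$, and $\p_z$ becomes $\p_y$.
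Let $\cH=H^{1/2}(\R^n_y)$, and for small $w\ne0$ put
\[
   \sk(w)=\chi_1(y)K(y+w,y)\in\cH .
\]
We call $\nu>n-3/2$ \emph{admissible} if
$\|\sk(r\,\cdot)\|_{L^2(S;\cH)}\le Cr^{-\nu}$ for all small $r$. By Proposition
\ref{prop:poly} and \eqref{eq:shells}, some $\nu$ is admissible. We must find an
admissible $\nu<n-1$.

Let $\nu$ be admissible and $\delta=1/2-\beta$. The equation $\cP_1k_r=0$ reads
$\Delta_w[\sk(r\,\cdot)]=rV_1\cdot X(\chi_1k_r)$. Use \eqref{eq:r1} with $m=1$,
then \eqref{eq:interior}, and (ii) for the region $|y|\ge2$. We get
\begin{equation}\label{eq:gain}
   \|\psi\,\Delta_w[\sk(r\,\cdot)]\|_{H^{-1}(\R^n_w;\cH)}\le Cr^{\delta-\nu}.
\end{equation}
So $\sk$ is almost harmonic, and it has an expansion of the kind introduced by
Bers \cite{Be}.

\begin{lem}\label{lem:Bers}
Let $\nu\ge n-1$ be admissible, and let $\mu\in[\nu-\delta,\nu)$ be a
non-integer. Then $\sk=p+e$, where
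\[
   \|e(r\,\cdot)\|_{H^1(S;\cH)}\le Cr^{-\mu},
\]
and $p$ is an $\cH$-valued harmonic function in $\R^n\setminus\{0\}$,
homogeneous of degree $-j$. Here $j$ is the integer in $(\mu,\nu]$, and $p=0$ if
there is no such integer.
\end{lem}
\begin{proof}
Let $l=\lfloor\mu\rfloor$, so that $l\ge n-2$. For large $i$ set
$g_i=\psi\,\Delta_w[\sk(2^{-i}\,\cdot)]$. By \eqref{eq:gain} its
$H^{-1}(\R^n;\cH)$ norm is $O(2^{i\mu})$. Let $e_i$ be $-E*g_i$ minus those terms
of its multipole expansion at infinity that have degree at least $-l$, including
the logarithmic term if $n=2$. Then $\Delta e_i=g_i$ for $w\neq0$, and
\[
 \|e_i(t\,\cdot)\|_{H^1(S;\cH)}\le C2^{i\mu}
 \begin{cases} t^{-l-1},& t\ge1,\\ t^{-l}(1+|\log t|),& t\le1.\end{cases}
\]
Since $l<\mu<l+1$, the sum $e'(w)=\sum_ie_i(2^iw)$ converges and satisfies the
bound stated for $e$. The function $\sk-e'$ is harmonic in a punctured ball and
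is $O(|w|^{-\nu})$. Hence it is a regular harmonic function plus finitely many
multipoles of degree at least $-\nu$. All of these terms, except the one of
degree $-j$, can be included in $e$.
\end{proof}

\begin{lem}\label{lem:p}
In Lemma \ref{lem:Bers} one always has $p=0$.
\end{lem}
\begin{proof}
Suppose that the integer $j$ exists. Then $j\ge n-1$, and
$r^j\sk(r\,\cdot)\to p$ in $H^1(S;\cH)$. By (ii), $p(y,w)=0$ for
$y\notin\ov\Omega$. For $|y|<2$ the equation $\cP_3k_r=0$ takes the form
\[
  2\,\p_y\cdot\p_wk_r-r\Delta_yk_r
  =\big(V_1(y+rw)-V_2(y)\big)\cdot\p_wk_r+r\p_y\cdot(V_2k_r).
\]
Multiply by $r^j$ and let $r\to0$. Translation is continuous on $V_1$ in
$C^{\gamma'}$ for $-1/2<\gamma'<\gamma$, so Lemma \ref{lem:mult} allows us to
pass to the limit. We obtain
\begin{equation}\label{eq:transport}
   2\,\p_y\cdot\p_wp=W(y)\cdot\p_wp\qquad\text{for }y\in\R^n .
\end{equation}
We regard $p$ as a compactly supported $H^{1/2}$ function of $y$, with values in
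the finite dimensional space $\mathcal Y_j$ of harmonic functions of degree $-j$.

Let $n\ge3$. For $\xi\in\C^n\setminus\{0\}$ the map
$\xi\cdot\p_w:\mathcal Y_j\to\mathcal Y_{j+1}$ is injective. Indeed, an element of
its kernel is holomorphic on the planes, or constant on the lines, parallel to
the span of $\operatorname{Re}\xi$ and $\operatorname{Im}\xi$. Almost all of these
miss the origin, and the function tends to zero at infinity, so it vanishes by
Liouville's theorem. By compactness $|\xi\cdot\p_wh|\ge c|\xi||h|$ for
$h\in\mathcal Y_j$. Put $\tilde p=e^{my_1}p$. Taking the Fourier transform in $y$,
and then using \eqref{eq:transport} and Lemma \ref{lem:mult}, we find
\[
  cm\|\tilde p\|_{1/2,m}\le\|(\p_y-me_1)\cdot\p_w\tilde p\|_{-1/2,m}
  \le Cm^\beta\|\tilde p\|_{1/2,m}.
\]
For large $m$ this gives $p=0$.

If $n=2$, then $p=\sum_\pm a_\pm(y)(w_1\pm iw_2)^{-j}$. With $\xi=(1,\pm i)$,
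equation \eqref{eq:transport} says that $\xi\cdot(2\nabla-W)a_\pm=0$. Applying
$\ov\xi\cdot\nabla$ we get $L^t_Va_\pm=0$, where
$V=-(\xi\cdot W)\ov\xi/2$. As $a_\pm$ has compact support in $B$, it vanishes by
\eqref{eq:apriori}.
\end{proof}

If $\nu\ge n-1$ is admissible, the two lemmas show that every non-integer
$\mu\in[\nu-\delta,\nu-\delta/2]$ is admissible. Note that $\mu>n-3/2$, because
$\delta<1/2$. After finitely many steps we reach an admissible $\nu<n-1$. This
proves Proposition \ref{prop:K}, and with it Theorem \ref{thm:main}.

\section{Appendix A -- The direct problem and the exponent $-1/2$}

\begin{lem}\label{lem:direct}
Let $V\in C^\gamma(\R^n,\R^n)$ with $-1/2<\gamma<0$. The map
$u\mapsto(L_Vu,u|_{\p\Omega})$ is an isomorphism from $C^{2+\gamma}(\Omega)$ onto
$C^\gamma(\Omega)\times C^{2+\gamma}(\p\Omega)$. In a ball of small radius $r$,
the solution of $L_Vu=0$ with boundary value $x_i$ satisfies
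$|\nabla u-e_i|\le Cr^{1+\gamma}$.
\end{lem}
\begin{proof}
For $V=0$ the isomorphism is \cite[Theorem 8.34]{GT}. The operator $V\cdot\nabla$
is bounded from $C^{3/2}$ to $C^\gamma$, and hence compact on $C^{2+\gamma}$. So
the map is Fredholm of index zero.

In a small ball, rescaled to unit size, the drift is small by \eqref{eq:scale}.
The Dirichlet problem there is solved by a Neumann series, and the solution
differs from the harmonic one by a relative error $O(r^{1+\gamma})$ in
$C^{2+\gamma}$. This proves the last assertion. The same series converges for the
mollifications of $V$, and their solutions converge to the one for $V$. So the
solution operator in a small ball preserves positivity.

To prove injectivity, let $u$ be real, with $L_Vu=0$, $u|_{\p\Omega}=0$ and
$M=\max u>0$. Among the points where $u=M$ choose one, $x_0$, with the largest
first coordinate, and rescale a small ball around it to the unit ball. Fix a
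smooth $\varphi\ge0$ on the unit sphere, not identically zero and supported in
$\{x_1>0\}$. If the ball is small, the solution with boundary value $\varphi$ is
positive at the centre. On the sphere $M-u\ge c\varphi$ for some $c>0$. Hence
$u(x_0)<M$, a contradiction. The same applies to $-u$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $V_0\in C_0^\infty(\Omega,\R^n)$, $a\in C_0^\infty(\Omega,\R)$, and
\[
   V^{(k)}=V_0+k^{1/2}a(x)\big(\cos(kx_1)e_1+\sin(kx_1)e_2\big),\qquad
   V^{(\infty)}=V_0-\tfrac12a^2e_2 .
\]
We claim that $\Lambda_{V^{(k)}}f\to\Lambda_{V^{(\infty)}}f$ uniformly for each
smooth $f$. Given $u\in C^\infty(\ov\Omega)$, put
\[
   u^{(k)}=u+k^{-3/2}u_1(x,kx_1)+k^{-2}u_2(x,kx_1),
\]
where $u_1(x,t)=-a(\cos t\,\p_1u+\sin t\,\p_2u)$. The mean in $t$ of
$a\cos t\,\p_tu_1$ is $-a^2\p_2u/2$. Let $u_2$ be the periodic function of mean
zero with $\p_t^2u_2=a\cos t\,\p_tu_1+a^2\p_2u/2$. The terms of order $k^{1/2}$
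cancel, and
\[
   L_{V^{(k)}}u^{(k)}=L_{V^{(\infty)}}u+O(k^{-1/2})
\]
uniformly. A solution of $L_{V^{(\infty)}}u=1$ thus provides uniformly bounded
barriers for $L_{V^{(k)}}$. By the maximum principle, the solutions of
\eqref{eq:main} for $V^{(k)}$ converge uniformly to the solution for
$V^{(\infty)}$. The differences are harmonic near $\p\Omega$ and vanish on it, so
the claim follows.

Fix $a\not\equiv0$ and put $V_*=-a^2e_2/2$. By Theorem \ref{thm:main} there is a
smooth $f$ with $\Lambda_{V_*}f\ne\Lambda_0f$. Starting from $V_*$, apply the
claim $N$ times with $a/\sqrt N$ in place of $a$. At each step we replace one
summand $V_*/N$ by an oscillating field of much higher frequency than the
previous ones. We end with
\[
   V_N=N^{-1/2}\sum_{i=1}^Nk_i^{1/2}a(x)\big(\cos(k_ix_1)e_1+\sin(k_ix_1)e_2\big).
\]
If the $k_i$ increase fast enough, then
$|\Lambda_{V_N}f-\Lambda_{V_*}f|\le1/N$ and
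$\|V_N\|_{C^{-1/2}}\le CN^{-1/2}$.
\end{proof}

\section{Appendix B -- Two Carleman estimates}

Both estimates rest on the identity
\begin{equation}\label{eq:comm}
  \|(\mathcal S+\mathcal A)u\|^2=\|\mathcal Su\|^2+\|\mathcal Au\|^2
  +([\mathcal S,\mathcal A]u,u)_{L^2},
\end{equation}
where $\mathcal S$ is symmetric and $\mathcal A$ is antisymmetric. The first one
is a version of the estimate of Salo and Tzou \cite{ST}. We include a proof
because we let $M$ grow with $\tau$.

\begin{prop}\label{prop:CE1}
Let $s\in\R$, $\tau=|\zeta|$ and $\varphi=\zeta\cdot x+M|x|^2/2$. There is $C$
such that for $C\le M\le\tau/C$ and $u\in C_0^\infty(B)$
\[
   \tau\sqrt M\,\|u\|_{s+2,\tau}\le C\|e^\varphi\Delta e^{-\varphi}u\|_{s,\tau}.
\]
\end{prop}
\begin{proof}
Here $\mathcal S=\Delta+|\nabla\varphi|^2$ and
$\mathcal A=-2\nabla\varphi\cdot\nabla-nM$, so that
$[\mathcal S,\mathcal A]=4M(-\Delta+|\nabla\varphi|^2)$. On $2B$ the gradient
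$|\nabla\varphi|$ is comparable to $\tau$, and
$\|\Delta u\|\le\|\mathcal Su\|+C\tau^2\|u\|$. Thus \eqref{eq:comm} gives the case
$s=0$ for $u\in C_0^\infty(2B)$.

Apply this case to $\chi J^su$, where $J=(1-\Delta/\tau^2)^{1/2}$ and
$\chi\in C_0^\infty(2B)$ equals $1$ near $\ov B$. The function $(1-\chi)J^su$ is
$O(\tau^{-\infty})\|u\|_{s,\tau}$ in every Sobolev norm. The operator
$\tau^{-2}e^\varphi\Delta e^{-\varphi}$ is semiclassical with parameter $1/\tau$,
and its coefficients are uniformly smooth on $2B$. Commuting it with $\chi J^s$
therefore produces an error at most $C\tau\|u\|_{s+2,\tau}$ in the estimate. This
is absorbed when $M$ is large.
\end{proof}

\begin{prop}\label{prop:CE2}
Let $F$, $\Phi$, $\Sigma$, $\lambda_z$ and $q$ be as in section \ref{sec:poly}.
If $\varepsilon>0$ is small enough, there are $C$ and $m_0$ such that for
$m\ge m_0$, $0<r\le1$ and $v\in C_0^\infty(\Sigma)$
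\[
   m^{3/2}\|\lambda_zqv\|\le C\|q\,e^{m\Phi}(\p_z\cdot\p_w)e^{-m\Phi}v\| .
\]
\end{prop}
\begin{proof}
Regard $F$ as a radial function of $w$. The conjugated operator is
\[
   P=(\p_z-m\varepsilon z)\cdot(\p_w-m\nabla F)=\mathcal S+\mathcal A,
\]
with
\[
   \mathcal S=\p_z\cdot\p_w+m^2\varepsilon\,z\cdot\nabla F,\qquad
   \mathcal A=-m\varepsilon\,z\cdot\p_w-m\nabla F\cdot\p_z .
\]
Put $u=qv$. It is a Schwartz function, supported in $1/8<|w|<4$. Computing the
commutator, we get from \eqref{eq:comm}
\begin{multline*}
 \|Pu\|^2\ge\|\mathcal Au\|^2
  +m\varepsilon\big(\|\p_wu\|^2+m^2\||\nabla F|u\|^2\big)\\
  +m\int\nabla^2F(\p_zu,\ov{\p_zu})+m^3\varepsilon^2\int\nabla^2F(z,z)|u|^2 .
\end{multline*}
Below $c$ and $C$ depend only on $n$ and $F$. On the shell we have
$|\nabla F|\ge c$. The tangential eigenvalues of $\nabla^2F$ equal $F'/|w|>0$, and
hence
\[
   \nabla^2F(\xi,\ov\xi)\ge c|\xi|^2-C|\nabla F\cdot\xi|^2 .
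\]
Moreover $\nabla F\cdot\p_zu=-m^{-1}\mathcal Au-\varepsilon z\cdot\p_wu$. It
follows that
\begin{multline*}
 \|Pu\|^2\ge(1-C/m)\|\mathcal Au\|^2+cm\|\p_zu\|^2
  +cm\varepsilon\big(\|\p_wu\|^2+m^2\|u\|^2\big)\\
  -Cm\varepsilon^2\big(\||z|\p_wu\|^2+m^2\||z|u\|^2\big).
\end{multline*}
The commutator $[z,q]$ is a Fourier multiplier with symbol bounded by $Cq/m$,
uniformly in $r$. Multiplication by a cutoff of $z$ is bounded in the norm
$\|q\,\cdot\|$. Therefore $\||z|qg\|\le C\|qg\|$ for $g$ supported in $|z|\le4$,
and we use this for $g=v$ and $g=\p_wv$. For a fixed small $\varepsilon$ and
large $m$ we conclude that
\[
   \sqrt m\,\big(\|\p_zu\|+\|\p_wu\|+m\|u\|\big)\le C_\varepsilon\|Pu\| .
\]
Finally $Pu=qPv+[P,q]v$, and
\[
   \|[P,q]v\|=m\varepsilon\|[z,q]\cdot(\p_w-m\nabla F)v\|
   \le C(\|\p_wu\|+m\|u\|).
\]
This term is absorbed for large $m$. Since
$m\|\lambda_zu\|\le\|\p_zu\|+m\|u\|$, the estimate follows.
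\end{proof}

\end{document}
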